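\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cW}{\mathcal W}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ah}{a_{\mathrm{hom}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1} }

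\title{\textbf{Radiative transfer and the optimal time of homogenization for waves in strongly correlated coefficient fields}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the acoustic wave equation in dimension $d\ge2$. The coefficient $a(\cdot/\e)$ is a function of a Gaussian field whose covariance decays like $|x|^{-\beta}$, with $0<\beta<2$. The medium does not depend on time, and its ellipticity contrast is fixed and arbitrary. We prove that at times of order $\e^{-\beta}$ the wave energy converges in probability to the solution of a radiative transfer equation. The scattering kernel is explicit in terms of the correctors, and its total cross-section is infinite when $\beta\le1$. We also find the time at which homogenization breaks down: $\e^{-\beta/(2-\beta)}$ for $\beta<1$ and $\e^{-\beta}$ for $\beta>1$. At that time the wave acquires a fractional Brownian phase in the first case, and its mean is exponentially damped in the second.
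\end{abstract}

\tableofcontents

\section{Introduction}

By the work of Kozlov \cite{Ko} and of Papanicolaou and Varadhan \cite{PV}, an elliptic operator $\cL_\e:=-\nabla\cdot a(\frac\cdot\e)\nabla$ with stationary ergodic coefficients behaves like $-\nabla\cdot\ah\nabla$ as $\e\downarrow0$. The constant matrix $\ah$ is computed from the correctors $\phi_k$, $k\in\R^d$:
\[
-\nabla\cdot a(k+\nabla\phi_k)=0,\qquad \ah k=\E[a(k+\nabla\phi_k)].
\]
When $a$ is a function of a Gaussian field with covariance of order $|x|^{-\beta}$, the rates of convergence are now understood. Gloria, Neukamm and Otto \cite{GNO1,GNO2} treated the elliptic problem, and Clozeau \cite{Cl} obtained the optimal decay of the associated parabolic semigroup.

The present article starts from \cite{Cl} and replaces the heat flow by the wave flow. This flow is unitary, so the small errors made by homogenization accumulate instead of being damped. Two questions arise. For how long does the homogenized wave equation describe the solution? Which equation takes over afterwards?

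The first question was studied by Benoit and Gloria \cite{BG} and by Duerinckx, Gloria and Ruf \cite{DGR}. For $\beta<2$, which is the range in which correctors grow algebraically, \cite[Theorem 3]{DGR} bounds the error of the two-scale expansion by $\e^{\beta/2}(1+t)^{2-\beta/2}$. This gives homogenization for $t\ll\e^{-\beta/(4-\beta)}$.

The expected answer to the second question is a radiative transfer equation \cite{RPK}. Rigorous derivations assume that the disorder is weak. For short-range correlations they go back to Spohn \cite{Sp} and Erd\H os and Yau \cite{EY} for the Schr\"odinger equation, and to Lukkarinen and Spohn \cite{LS} for lattice waves. For long-range correlations, Bal, Komorowski and Ryzhik \cite{BKR} discovered a fractional Brownian phase, and Gomez \cite{Go1,Go2} showed that it precedes a kinetic regime with a singular kernel. These works concern weak potentials that also fluctuate in time. Fractional travel times are known for layered media \cite{MS} and in the paraxial regime \cite{BGS}. The singular transfer equation itself is analyzed in \cite{GPR}.

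We answer both questions for the full wave equation in a static medium of fixed contrast.
\begin{itemize}
\item[(i)] For every $\beta\in(0,2)$, the energy at time $\e^{-\beta}$ is self-averaging and solves a radiative transfer equation (Theorem \ref{th1}).
\item[(ii)] For $\beta\neq1$, homogenization holds for $t\ll T_\e$, where $T_\e=\e^{-\beta/(2-\beta)}$ if $\beta<1$ and $T_\e=\e^{-\beta}$ if $\beta>1$ (Theorem \ref{th2}).
\item[(iii)] Unless an explicit matrix $K$ vanishes, this time is optimal: at any positive multiple of $T_\e$, no deterministic function approximates the wave (Corollary \ref{cor1}).
\end{itemize}
We know of no earlier derivation of the kinetic equation in a static medium with such correlations, even at weak disorder.

Our approach combines the estimates of \cite{Cl,GNO1} with the random matrix methods of Black, Drogin and Hern\'andez \cite{BDH1,BDH2}. From the latter we take the use of the noncommutative Khintchine inequality, of Gaussian integration by parts for the resolvent, and of $L^4$ bounds in place of crossing diagrams. Their a priori estimates perturb the free evolution. For $\beta<1$ this is impossible at the kinetic time, since the wave has by then undergone polynomially many collisions. We obtain the a priori bounds from a positive commutator in the spirit of Mourre \cite{Mo}, and we only use equations in which the disorder enters through a commutator. That the first Wiener chaos, with the same matrix $K$, governs the fluctuations of the \emph{elliptic} problem is due to Duerinckx, Fischer and Gloria \cite{DFG}.

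Section \ref{s2} contains the assumptions and the results. Section \ref{s3} explains the strategy and states the auxiliary results, and Section \ref{s4} contains the proofs. The tools taken from the literature are collected in the appendices.

\section{Assumptions, notations and main results}\label{s2}

\subsection{Assumptions and notations}

\textbf{Assumptions on the coefficient field.} Let $d\ge2$ and $0<\beta<2$. Let $g$ be a real, centered, stationary Gaussian field with $\E[g(x)g(0)]=\int e^{iq\cdot x}S(q)\,dq$. We assume that for all multi-indices $j$, all $N$ and all $q\ne0$,
\begin{equation}\label{hypS}
|\partial^j\sqrt S(q)|\lesssim_{j,N}|q|^{\frac{\beta-d}2-|j|}\la q\ra^{-N},\qquad
\lim_{t\downarrow0}t^{d-\beta}S(tq)=S_0(q)>0,
\end{equation}
where $\la q\ra=(1+|q|^2)^{1/2}$. Then $S_0$ is smooth and homogeneous of degree $\beta-d$, and the covariance is $O(\la x\ra^{-\beta})$. The covariance $\la x\ra^{-\beta}$ is an example. We set
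\[
a(x):=A(g(x)),
\]
where $A\in C^3_b(\R)$ takes symmetric values and $\lambda\le A\le\lambda^{-1}$ for some $\lambda>0$. This class is invariant under linear changes of variables, so we normalize $\ah=\mathrm{Id}$. We define a symmetric matrix $K$ by
\begin{equation}\label{defK}
k\cdot Kk':=\E\big[(k+\nabla\phi_k)\cdot A'(g)(k'+\nabla\phi_{k'})\big].
\end{equation}
It is positive definite if, for instance, $A'>0$.

\medskip\noindent\textbf{General notations.} We write $D=-i\nabla$ and $\hat k=k/|k|$, and $\hat f$ is the unitary Fourier transform. Unlabelled norms are $L^2$ norms or operator norms. Constants in $\lesssim$ never depend on $\e$, which is assumed small. We set
\[
\nu:=\e^{\beta/2},\qquad T_\e:=\e^{-\frac\beta{2-\beta}}\ \text{ if }\beta<1,\qquad T_\e:=\e^{-\beta}\ \text{ if }\beta\ge1 .
\]
The field $g_\e:=g(\cdot/\e)$ has spectral density $S_\e(q)=\e^dS(\e q)$. Thus $\nu^{-2}S_\e\lesssim|q|^{\beta-d}$, and $\nu^{-2}S_\e\to S_0$ locally uniformly away from $0$.

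\medskip\noindent\textbf{Waves.} For $f\in L^2(\R^d)$ we study
\[
\psi_\e(t):=e^{-it\sqrt{\cL_\e}}f,\qquad\bar\psi(t):=e^{-it|D|}f .
\]
They solve the heterogeneous and the homogenized wave equation. If $f$ is real and
\begin{equation}\label{wave}
\partial_t^2u_\e-\nabla\cdot a(\tfrac\cdot\e)\nabla u_\e=0,\qquad u_\e(0)=0,\qquad\partial_tu_\e(0)=f,
\end{equation}
then $\psi_\e=\partial_tu_\e-i\sqrt{\cL_\e}\,u_\e$.

\medskip\noindent\textbf{The radiative transfer equation.} For $|k|=|k'|$, set
\begin{equation}\label{kernel}
\sigma(k,k'):=\frac\pi2\,S_0(k-k')\,\frac{(k\cdot Kk')^2}{|k|^2},\qquad
\cC b(k):=\int_{|k'|=|k|}\sigma(k,k')\big(b(k')-b(k)\big)\,dk',
\end{equation}
where $dk'$ is the surface measure. The integral converges absolutely for Lipschitz $b$. The limit equation is
\begin{equation}\label{RTE}
\partial_\tau\mu+\hat k\cdot\nabla_x\mu=\cC\mu,\qquad\mu_0=\delta_0(dx)\,|\hat f(k)|^2dk .
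\end{equation}
A solution is a family of nonnegative measures on $\R^d\times(\R^d\setminus\{0\})$, of bounded mass, such that for all smooth compactly supported $b$,
\[
\int b\,d\mu_\tau=\int b\,d\mu_0+\int_0^\tau\!\!\int(\hat k\cdot\nabla_xb+\cC b)\,d\mu_{\tau'}\,d\tau' .
\]
It exists and is unique by Lemma \ref{lemkin}.

\subsection{Main results}

\begin{theorem}[Radiative transfer]\label{th1}
Let $0<\beta<2$, $f\in L^2(\R^d)$ and $\tau\ge0$, and set $t=\tau\e^{-\beta}$. For all $b\in C_c^\infty(\R^d\times(\R^d\setminus\{0\}))$,
\[
\big\la\psi_\e(t),\,b(\e^\beta x,D)\psi_\e(t)\big\ra\longrightarrow\int b\,d\mu_\tau\qquad\text{in probability as }\e\downarrow0 .
\]
If $f$ is real and $u_\e$ solves \eqref{wave}, then for all $b\in C_c^\infty(\R^d)$, in probability,
\begin{equation}\label{energy}
\int b(\e^\beta x)\Big(|\partial_tu_\e|^2+\nabla u_\e\cdot a(\tfrac x\e)\nabla u_\e\Big)(t,x)\,dx\longrightarrow\int b(x)\,d\mu_\tau .
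\end{equation}
\end{theorem}

The second result concerns the wave itself. Define
\[
\gamma(k):=\begin{cases}
\displaystyle\frac{(k\cdot Kk)^2}{8|k|^2}\int_{\R^d}S_0(q)\Big|\int_0^1e^{itq\cdot\hat k}dt\Big|^2dq&\text{if }\beta<1,\\[3mm]
\displaystyle\frac12\int_{|k'|=|k|}\sigma(k,k')\,dk'&\text{if }\beta>1 .
\end{cases}
\]
Each integral is finite in the stated range of $\beta$.

\begin{theorem}[Time of homogenization]\label{th2}
Let $\beta\in(0,1)\cup(1,2)$ and $f\in L^2(\R^d)$.
\begin{itemize}
\item[(i)] If $t_\e/T_\e\to0$, then $\sup_{0\le t\le t_\e}\E\|\psi_\e(t)-\bar\psi(t)\|^2\to0$.
\item[(ii)] For all $\tau\ge0$,
\[
\|\E\psi_\e(\tau T_\e)\|^2\longrightarrow\int\exp\big(-2\gamma(k)\,\tau^{\max\{2-\beta,1\}}\big)|\hat f(k)|^2dk .
\]
\item[(iii)] If $\beta<1$, then for all $\tau\ge0$,
\[
\sup_{0\le t\le\tau T_\e}\E\big\|\psi_\e(t)-e^{-i\Theta_\e(t,D)}\bar\psi(t)\big\|^2\to0,\qquad
\Theta_\e(t,k):=\frac{k\cdot Kk}{2|k|}\int_0^tg_\e(t'\hat k)\,dt' .
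\]
For fixed $k$, the finite-dimensional laws of $\tau\mapsto\Theta_\e(\tau T_\e,k)$ converge to those of the fractional Brownian motion with variance $2\gamma(k)\tau^{2-\beta}$.
\end{itemize}
\end{theorem}

The infimum of $\E\|\psi_\e-u\|^2$ over deterministic $u$ equals $\|f\|^2-\|\E\psi_\e\|^2$. Moreover $\gamma>0$ almost everywhere when $K\ne0$. So (ii) shows that (i) is sharp.

\begin{cor}[Optimality]\label{cor1}
If $\beta\ne1$, $K\ne0$, $f\ne0$ and $\tau>0$, then
\[
\lim_{\e\downarrow0}\ \inf_{u\in L^2(\R^d)}\E\|\psi_\e(\tau T_\e)-u\|^2>0 .
\]
\end{cor}

\begin{rem}
For $\beta>1$, the damping rate $\gamma$ is homogeneous of degree $1+\beta$, in place of the degree $1+d$ of Rayleigh's law. For $\beta<1$, $\cC$ is an operator of order $1-\beta$ on the sphere. In the range $T_\e\lesssim t\ll\e^{-\beta}$ the phase is random, although the energy has not yet been deflected.
\end{rem}

\begin{rem}\label{rem2}
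For $\beta=1$, Theorem \ref{th1} holds, and Theorem \ref{th2}(i) holds with $t_\e=\e^{-1+\kappa}$ for every $\kappa>0$. We expect a logarithmic correction to the sharp time in this case, and do not prove it. We do not treat $\beta\ge2$, or the longer time scales that appear when $K=0$.
\end{rem}

\section{Structure of the proof}\label{s3}

\subsection{Main steps and heuristic arguments}

A wave of unit wavelength sees, formally, the medium $\ah+Kg_\e$. The part of $g_\e$ that varies on scale $r$ has amplitude
\[
\alpha_r:=\nu r^{-\beta/2}.
\]
In a time $t\ge r\ge1$, this part shifts the phase by $\alpha_r(rt)^{1/2}$ and the direction by $\alpha_r(t/r)^{1/2}$. Summing over dyadic $r$ gives the two times $T_\e$ and $\nu^{-2}$. The extra factor $1/r$ in the deflection will appear below as the gain from a commutator with a function of $D$. The proof has three steps.
\begin{itemize}
\item[I)] We replace $\sqrt{\cL_\e}$ by $H=h(D)+V$, with $V$ a Gaussian operator of size $\nu$ (Proposition \ref{propred}). This is the only step that uses homogenization.
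\item[II)] We bound the resolvent of $H$ locally in space, down to distance $\nu^2$ from the spectrum (Lemma \ref{lemapr}). We then show that it is locally close to the free resolvent (Proposition \ref{proploc}). In physical terms, the wave does not return to a place where it has been scattered.
\item[III)] Gaussian integration by parts then turns the commutator $[V,b(D)]$ into the collision operator.
\end{itemize}

\noindent\textbf{Conventions.} We write $X\prec m$ if $\|X\|_{L^p(\Omega)}\lesssim_{p,\kappa}\e^{-\kappa}m$ for all $p<\infty$ and $\kappa>0$, uniformly in the parameters. This relation is stable under products, integrals, and maxima of $\e^{-C}$ terms. An event is \emph{overwhelming} if its complement has probability $O(\e^N)$ for all $N$. If $X\prec\e^{-C}$ and $m\ge\e^C$, then $X\prec m$ holds exactly when $\{|X|\le\e^{-\kappa}m\}$ is overwhelming for all $\kappa$. Our resolvents are $\e^{-C}$-Lipschitz in the spectral parameter, so suprema over this parameter can be inserted in such bounds. The letter $\delta$ denotes a positive exponent, depending on $d$ and $\beta$, which may change from line to line. Estimates that involve a symbol $b\in C_c^\infty(\R^d)$ are uniform on bounded sets of symbols, and we often write $b$ for $b(D)$.

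For $y\in\mathbb Z^d$, let $\one_y$ be the indicator of $y+[0,1)^d$. An operator $X$ is \emph{quasi-local} if $\|\one_yX\one_{y'}\|\lesssim_N\la y-y'\ra^{-N}$ for all $N$. For a cube $Q$ of side $r_Q$ and center $x_Q$, set
\[
w_Q(x):=\Big\la\frac{x-x_Q}{r_Q}\Big\ra,\qquad\|X\|_{Q,N}:=\sup_{y,y'}w_Q(y)^N\la y-y'\ra^N\|\one_yX\one_{y'}\| .
\]
We write $\|X\|_Q\lesssim m$ if every $L^p(\Omega)$ norm of every $\|X\|_{Q,N}$ is $\lesssim_{p,N}m$, and similarly with $\prec$. For $r_Q\ge1$, Schur's test gives $\|w_Q^dXw_Q^d\|\lesssim\|X\|_{Q,N}$ when $N$ is large.

\subsection{Reduction to a Gaussian operator}

All the statements of Section \ref{s2} are stable under $L^2$ approximation of $f$, so we assume $\hat f\in C_c^\infty(\R^d\setminus\{0\})$. Fix compact intervals $I_0,I\subset(0,\infty)$ with $I_0\subset\operatorname{int}I$, and $\chi\in C_c^\infty(\operatorname{int}I_0)$. We choose them so that $\chi(|k|)=1$ near the support of $\hat f$ and near the $k$-support of the test function in Theorem \ref{th1}. Let $h_0$ be smooth and nondecreasing on $[0,\infty)$, constant near $0$ and near $\infty$, and equal to the identity near $I$. Set
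\[
G:=(1+\cL_\e)^{-1},\qquad\cH:=h_0(\sqrt{\cL_\e})=F(G),\qquad\text{with }F\in C_c^\infty(\R).
\]
Let $\partial_\xi$ be the derivative with respect to $g_\e$ in the direction of a function $\xi$. By stationarity, there are symbols $h$ and $v$ such that
\[
\E\cH=h(D),\qquad\Gamma[\xi]:=\E\,\partial_\xi\cH,\qquad\Gamma[e^{i(k'-k)\cdot x}]\,e^{ik\cdot x}=v(k',k)\,e^{ik'\cdot x}.
\]
The symbol $h$ is real, and $v(k,k')=\overline{v(k',k)}$.

\begin{lemma}[Symbols]\label{lemsym}
The symbols $h,v$ and all their derivatives are bounded uniformly in $\e$. We have $h\to h_0(|\cdot|)$ uniformly on $\R^d$, and hence with all derivatives. For $|k|,|k'|$ near $I$,
\[
h(k)=|k|+O(\nu^2),\qquad v(k',k)=\frac{k'\cdot Kk}{|k|+|k'|}+O(\nu).
\]
\end{lemma}

We next split $g_\e$ into independent localized pieces. Let $r_0\in(\e/2,\e]$ be dyadic. Let $\sum_{r\ge r_0}\zeta_r^2=1$ be a smooth radial dyadic partition of unity, with $\zeta_r$ supported in $|q|\sim1/r$ for $r>r_0$, and in $|q|\gtrsim1/r_0$ for $r=r_0$. Take independent white noises $\mathsf w_r$. For each dyadic cube $Q$ of side $r\ge r_0$, put
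\[
g_Q:=(2\pi)^{d/2}(\sqrt{S_\e}\,\zeta_r)(D)(\one_Q\mathsf w_r).
\]
We may assume that $g_\e=\sum_Qg_Q$. By \eqref{hypS}, the multiplier is a Schwartz function at scale $1/r$ that vanishes near $0$. Hence $g_Q=r\nabla\cdot\tilde g_Q$, and Sobolev's embedding gives, for all $j,N,p$,
\begin{equation}\label{gQ}
\big\|\sup_xw_Q^N\,r^j|\nabla^j(g_Q,\tilde g_Q)|\big\|_{L^p(\Omega)}\lesssim\alpha_r .
\end{equation}
For $r_Q\ge2$ let $\xi_Q:=g_Q$. For $r_Q=1$ let $\xi_Q:=\sum_{Q'\subset Q}g_{Q'}$.

Let $\Lambda\sim\e^{-10}$ be dyadic. Let $\theta$ be a smooth cutoff at scale $\Lambda$, equal to $1$ on $B_\Lambda$ and supported in $B_{2\Lambda}$. Let $\cQ$ consist of the dyadic cubes of side $1\le r<\Lambda$ that meet $B_{10\Lambda}$, and of one more cube $Q_*$, of side $\Lambda$ and centered at $0$. We define $\xi_{Q_*}$ by requiring $\sum_{Q\in\cQ}\xi_Q=g_\e$. The Gaussian model is
\[
H:=h(D)+V,\qquad V:=\theta\,\Gamma[g_\e]\,\theta=\sum_{Q\in\cQ}V_Q,\qquad V_Q:=\theta\,\Gamma[\xi_Q]\,\theta .
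\]
The $V_Q$ are independent, centered, Gaussian and self-adjoint. We write $V_r:=\sum_{r_Q=r}V_Q$. Primes on random objects denote independent copies.

\begin{lemma}[First and second derivatives]\label{lemder}
Let $\varpi:=\nu+\e/\nu$. For $Q\in\cQ$ of side $r$ and $b\in C_c^\infty(\R^d)$,
\begin{equation}\label{VQ}
\|V_Q\|_Q+r\,\big\|[V_Q,b]\big\|_Q\lesssim\alpha_r,
\end{equation}
\begin{equation}\label{WQ}
\big\|\theta\,(\partial_{\xi_Q'}\partial_{g_\e''}\cH)\,\theta\big\|_Q\prec\varpi\,\alpha_r .
\end{equation}
The bound \eqref{VQ} also holds for $\Gamma[\xi_Q]$, for every dyadic cube of side $r\ge1$.
\end{lemma}

Summing \eqref{VQ} over $Q$ gives
\begin{equation}\label{Vloc}
\sup_{y,y'}\la y-y'\ra^N\|\one_yV\one_{y'}\|\prec\nu,\qquad\text{and in particular}\quad\|V\|+\|[V,x]\|\prec\nu .
\end{equation}

\begin{proposition}[Gaussian reduction]\label{propred}
For $0\le t\le\e^{-3}$,
\[
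\|\psi_\e(t)-e^{-itH}f\|\prec\varpi\,(1+t/T_\e).
\]
The right-hand side is $\lesssim\nu^\delta$ for $t\lesssim\nu^{-2}$.
\end{proposition}

\subsection{Resolvent estimates}

Let $z=E+i\eta$ with $E\in I$ and $\nu^2\le\eta\le1$. We set
\[
R=R(z):=(H-z)^{-1},\qquad Y=Y(z):=|H-z|^{-1/2},
\]
and define $R_0,Y_0$ in the same way from $h(D)$. The operator $Y^{-1}RY^{-1}$ is unitary. We write $z'=E'+i\eta$ for a second such parameter, and $Y'=Y(z')$. By \eqref{Vloc},
\begin{equation}\label{off}
\|(h(D)-E)Y\|\prec1+\nu\eta^{-1/2}\lesssim1 .
\end{equation}

\begin{lemma}[A priori bounds]\label{lemapr}
For $r\ge1$, $b\in C_c^\infty(\R^d)$ and deterministic quasi-local $Z$,
\begin{align}
\sup_x\|\one_{B_r(x)}Y\|^2+\sup_x\|\one_{B_r(x)}Y_0\|^2&\prec r,\label{A1}\\
\|Y'Z[V,b]Y\|&\prec\nu\eta^{-1/2},\label{A2}\\
\sup_{\|u\|=1}\sum_{r_Q=r}\|w_Q^{-d}Yu\|^4&\prec\nu^{-2}\min\{r,\ r^d\nu^{1/5}\}.\label{A3}
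\end{align}
\end{lemma}

\begin{lemma}[Comparison of evolutions]\label{lemcomp}
Fix $\eta\in[\nu^2,1]$, and let $H_j=h(D)+U_j$, $j=1,2$, be self-adjoint with $\|U_j\|\prec\nu$. Suppose that the event $\{\sup_{j,\,E\in I}\|Y_0U_jY_0\|\le\frac12\}$ is overwhelming, and that
\[
\sup_{E\in I}\|Y_0(U_1-U_2)Y_0\|+\eta^{-1/2}\|U_1-U_2\|\prec m .
\]
Then $\|(e^{-itH_1}-e^{-itH_2})f\|\prec\nu+m(1+\eta t)$ for $t\ge0$.
\end{lemma}

Put $s:=\beta/2$ if $\beta\le1$, and $s:=(\beta-1)/2$ if $\beta>1$. Define
\[
\|X\|_\loc:=\sup_{x\in\R^d,\ r\ge1}r^{-1-s}\|\one_{B_r(x)}X\one_{B_r(x)}\| .
\]
With $\E'$ the expectation in $V'$, define
\[
\cS[X]:=\E'\,V'XV',\qquad\cS_1[X]:=\E'\,[V',b]XV',\qquad\cS_2[X]:=\E'\,V'X[V',b].
\]
Finally, let $\sigma_\e(k,k'):=\nu^{-2}S_\e(k'-k)|v(k',k)|^2$ and
\[
\Sigma_z(k):=\int_{\R^d}\frac{\sigma_\e(k,k')}{h(k')-z}\,dk',\qquad
\Sigma^b_z(k):=\int_{\R^d}\sigma_\e(k,k')\frac{b(k')-b(k)}{h(k')-z}\,dk' .
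\]

\begin{lemma}[Self-energy]\label{lemself}
We have $\|\cS_1[X]\|+\|\cS_2[X]\|\lesssim\nu^2\|X\|_\loc$. Up to errors of norm $O(\e^8)$,
\begin{equation}\label{SR0}
\cS[R_0]=\theta^4\nu^2\Sigma_z(D),\qquad\cS_1[R_0]=-\cS_2[R_0]=\theta^4\nu^2\Sigma^b_z(D),
\end{equation}
and likewise at $\bar z$. On each set $\{\operatorname{Re}z\in I,\ 0<\pm\operatorname{Im}z\le1\}$, the map $z\mapsto\Sigma^b_z\in L^\infty(\R^d)$ is bounded and $s$-H\"older, uniformly in $\e$. If $\beta>1$, the bounds for $\cS_1$ and $\Sigma^b$ also hold for $\cS$ and $\Sigma$.
\end{lemma}

The next lemma says that Gaussian integration by parts is almost exact for a single realization.

\begin{lemma}[Contraction]\label{lemcon}
Let $M=e^{i\nu^2q\cdot x}$ for a fixed $q\in\R^d$. Let $u_1,u_2$ be translates of functions from a bounded set of Schwartz functions. Let $\Phi_1(V),\Phi_2(V)$ be nonempty products of resolvents of $H$ at $z,z',\bar z,\bar z'$, with $n$ factors in total. Set
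\[
\Xi(V,V'):=\big\la u_1,\Phi_1(V)\,M[V',b]\,\Phi_2(V)u_2\big\ra .
\]
Then, with $\partial_{V'}$ the derivative in the first argument in the direction $V'$,
\[
\big|\Xi(V,V)-\E'\,\partial_{V'}\Xi(V,V')\big|\prec\nu^\delta\eta^{2-n}.
\]
\end{lemma}

\begin{proposition}[Absence of returns]\label{proploc}
There is a constant $C_0\ge1$ such that, for $\eta=C_0\nu^2$,
\[
\sup_{E\in I}\|R-R_0\|_\loc\prec\nu^\delta .
\]
\end{proposition}

\subsection{The kinetic equation}

Define $\cC^n$ as in \eqref{kernel}, with the kernel $\sigma^n:=\sigma\cdot(1-\zeta(n|k-k'|))$. Here $0\le\zeta\le1$ is a smooth cutoff equal to $1$ near $0$. For $q\in\R^d$, set $\cA:=iq\cdot\hat k+\cC$ and $\cA^n:=iq\cdot\hat k+\cC^n$.

\begin{lemma}[Well-posedness]\label{lemkin}
Let $b\in C_c^\infty(\R^d\setminus\{0\})$. Then $e^{\tau\cA^n}b$ is smooth and supported on the centered spheres that meet $\supp b$. Locally uniformly in $\tau\ge0$,
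\begin{equation}\label{trunc}
\|(\cA-\cA^n)e^{\tau\cA^n}b\|_\infty\lesssim n^{-\beta}.
\end{equation}
Equation \eqref{RTE} has a unique solution. It conserves the mass and the distribution of $|k|$, and
\begin{equation}\label{dual}
\int e^{iq\cdot x}b(k)\,d\mu_\tau=\lim_{n\to\infty}\int(e^{\tau\cA^n}b)\,|\hat f|^2dk .
\end{equation}
\end{lemma}

\section{Proofs}\label{s4}

\subsection{Proof of the homogenization estimates}

We begin with deterministic locality bounds. Let $J:=\nabla G$ and $\Pi:=\nabla G\nabla^*$. The form of $1+\cL_\e$ stays coercive after conjugation by $e^{c\rho}$, if $\rho$ is bounded and $1$-Lipschitz and $c$ is small. So $G$, $J$ and $\Pi$ are quasi-local, uniformly in $\e$ and in the realization. Quasi-locality amounts to the boundedness of all iterated commutators with $x$. By Duhamel's formula, $e^{itG}$ is therefore quasi-local with constants polynomial in $t$, and $\cH=(2\pi)^{-1/2}\int\hat F(t)e^{itG}dt$ is quasi-local.

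With $A'=A'(g_\e)$ and $A''=A''(g_\e)$, we have
\begin{equation}\label{dG}
\begin{gathered}
\partial_\xi G=-J^*A'\xi J,\qquad\partial_\xi e^{itG}=i\int_0^te^{it'G}(\partial_\xi G)e^{i(t-t')G}dt',\\
\partial_\xi\partial_{\tilde\xi}G=-J^*A''\xi\tilde\xi J+J^*A'\xi\,\Pi A'\tilde\xi J+J^*A'\tilde\xi\,\Pi A'\xi J .
\end{gathered}
\end{equation}
The operator $\nabla e^{itG}J^*=\Pi+iJ\int_0^te^{it'G}dt'\,J^*$ is also quasi-local. Hence, for $X=\partial_\xi\cH$, $\nabla\partial_\xi\cH$ or $(\partial_\xi\cH)\nabla$,
\begin{equation}\label{crude}
\|\one_yX\one_{y'}\|\lesssim_N\la y-y'\ra^{-N}\sup_x\la x-y\ra^{-N}|\xi(x)| .
\end{equation}
The same bound holds for $\Gamma[\xi]$ in place of $\partial_\xi\cH$. It also holds for second derivatives, with a product of two such suprema.

\subsubsection{Proof of Lemma \ref{lemsym}: Symbols}

The bounds on $h$, $v$ and their derivatives follow from the quasi-locality of $\cH$ and from \eqref{crude}, by differentiating the plane waves in $k$ and $k'$. For a stationary square-integrable field $\Psi$, we have $G(e^{ik\cdot x}\Psi)=e^{ik\cdot x}G_k\Psi$. Here
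\[
G_k:=(1+\cL_k)^{-1},\qquad\cL_k:=-(\nabla+ik)\cdot a_\e(\nabla+ik),\qquad a_\e:=a(\cdot/\e),
\]
act on $L^2(\Omega)$. In particular $h(k)=\E[F(G_k)1]$. In this proof, norms are those of stationary fields. Until the end of Step 2, $k$ stays in a bounded set.

\step{Step 1. An approximate Bloch wave.} We use a massive version of the first-order ansatz of \cite{BG}. Let $\varphi$ be the stationary solution of $\varphi-\nabla\cdot a_\e(k+\nabla\varphi)=0$, and set $\Psi:=1+i\varphi$. Then $\E\Psi=1$ and $(\nabla+ik)\Psi=i(k+\nabla\varphi)-k\varphi$. Therefore
\[
(1+\cL_k)\Psi=1+|k|^2+\mathfrak r,\qquad\mathfrak r:=k\cdot\big(a_\e(k+\nabla\varphi)-k\big)+(\nabla+ik)\cdot(a_\e k\varphi).
\]
By \eqref{homog}, $\|\mathfrak r\|_{H^{-1}}\lesssim\nu$. With $n_k:=(1+|k|^2)^{-1}$, we get $G_k1=n_k\Psi-n_kG_k\mathfrak r$. Thus, in $L^2(\Omega)$,
\begin{equation}\label{bloch}
G_k1=n_k+O(\nu),\qquad(\nabla+ik)G_k1=in_k\big(k+\nabla\phi_k(\tfrac\cdot\e)\big)+O(\nu).
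\end{equation}

\step{Step 2. The symbol $h$.} Using the formula for $G_k1$ twice,
\[
\E[G_k1]=n_k-n_k\la G_k1,\mathfrak r\ra=n_k-n_k^2\la\Psi,\mathfrak r\ra+O(\nu^2).
\]
Moreover,
\[
\la\Psi,\mathfrak r\ra=\E\big[\varphi^2(1+k\cdot a_\e k)\big]+\E\big[(k+\nabla\varphi)\cdot a_\e(k+\nabla\varphi)\big]-|k|^2 .
\]
By the corrector equation, the last two terms combine into the energy of $\nabla\varphi-\nabla\phi_k(\cdot/\e)$. So $\la\Psi,\mathfrak r\ra=O(\nu^2)$ by \eqref{homog}. The spectral measure of $G_k$ in the state $1$ thus has mean $n_k+O(\nu^2)$, and its second moment about $n_k$ is $O(\nu^2)$. Taylor's formula gives $h(k)=F(n_k)+O(\nu^2)=h_0(|k|)+O(\nu^2)$. For large $k$, ellipticity gives $|h(k)-F(0)|\lesssim\E[G_k1]\le(1+\lambda|k|^2)^{-1}$. This proves the uniform convergence.

\step{Step 3. The symbol $v$.} By \eqref{bloch}, $e^{itG_k}1=e^{itn_k}+O(|t|\nu)$. Inserting this and \eqref{bloch} in the first line of \eqref{dG} gives
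\[
v(k',k)=-\frac{F(n_k)-F(n_{k'})}{n_k-n_{k'}}\,n_kn_{k'}\;k'\cdot Kk+O(\nu).
\]
Since $n_k-n_{k'}=n_kn_{k'}(|k'|^2-|k|^2)$, this is the claim.\qed

\subsubsection{Proof of Lemma \ref{lemder}: First and second derivatives}

\step{Step 1. Proof of \eqref{VQ}.} Let $\mathsf t_y$ be the translation by $y$. Stationarity gives $[\mathsf t_y,\Gamma[\xi]]=\Gamma[\mathsf t_y\xi-\xi]\,\mathsf t_y$. The operator $b(D)$ is an integral of translations against a Schwartz function. For $r\ge2$, both bounds for $\Gamma[\xi_Q]$ thus follow from \eqref{gQ} and \eqref{crude}.

For $r=1$, only the first bound needs a proof. We use $\Gamma[\partial_j\xi]=[\partial_j,\Gamma[\xi]]$, the relation $g_{Q'}=r'\nabla\cdot\tilde g_{Q'}$, and \eqref{crude}. The subcubes of side $r'\le1$ then contribute $\lesssim_\kappa(r')^{1-\kappa}\alpha_{r'}$, where $(r')^{-\kappa}$ accounts for the maximum over these subcubes. Since $\beta<2$, the sum over $r'$ is $\lesssim\nu$.

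The cutoff does not affect these bounds, because $\Lambda[\theta,b]$ is quasi-local. Finally, on $B_{5\Lambda}$ the field $\xi_{Q_*}$ satisfies the bounds \eqref{gQ} with $r=\Lambda$. Its values outside this ball contribute $O(\e^N)$ by \eqref{crude}. This covers $Q_*$.

\step{Step 2. Proof of \eqref{WQ}.} By \eqref{gQ} and \eqref{crude}, all the seminorms in \eqref{WQ} are $\prec\e^{-C}$, with $C$ independent of $N$. By interpolation, it is enough to bound the operator norm. For the same reason, we may discard from $\xi'_Q$ and $g''_\e$ the cubes $Q'$ at distance more than $\Lambda^2\max\{1,r_{Q'}\}$ from the origin.

Let $\xi$ be the part of $\xi'_Q$ carried by the remaining cubes of side $r_1$. Let $\tilde\xi$ be the part of $g''_\e$ carried by those of side $r_2$. Then $\|\xi\|_\infty\prec\alpha_{r_1}$ and $\|\tilde\xi\|_\infty\prec\alpha_{r_2}$. We claim that
\begin{equation}\label{dGbounds}
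\|\partial_\xi G\|\prec\alpha_{r_1}\min\{r_1,1\},\qquad
\|\partial_\xi\partial_{\tilde\xi}G\|\prec\alpha_{r_1}\alpha_{r_2}\min\{r_1,r_2,1\}.
\end{equation}
When the minimum equals $1$, this follows from \eqref{dG}. Otherwise we may assume by symmetry that it equals $r_1$. Up to adjoints, each term in \eqref{dG} has the form $J^*\xi Z$, where $Z$ is one of
\[
A'J,\qquad A''\tilde\xi J,\qquad A'\Pi A'\tilde\xi J .
\]
These operators are independent of $\xi$. Their norms are $\prec m$, with $m=1,\alpha_{r_2},\alpha_{r_2}$ respectively. Lemma \ref{lemmor}, used twice in the last case, gives $\|\one_{B_{r_1}(x)}Z\|\prec r_1m$ and $\|\one_{B_{r_1}(x)}J\|\prec r_1$. Now \eqref{dGbounds} follows from Lemma \ref{lemnck}, applied to the pieces $g'_{Q'}$ of $\xi$.

It remains to sum over the scales. We have $\sum_{r_1}\alpha_{r_1}\min\{r_1,1\}\lesssim\nu$. For $r_0\le r_1,r_2\le1$, we have
\[
\alpha_{r_1}\alpha_{r_2}\min\{r_1,r_2\}\le\nu^2\min\{r_1,r_2\}^{1-\beta}\lesssim\nu^2+\e=\varpi\nu,
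\]
and there are $O(\log^2\e)$ such pairs. Since $\|\partial_\xi\partial_{\tilde\xi}\cH\|\lesssim\|\partial_\xi\partial_{\tilde\xi}G\|+\|\partial_\xi G\|\|\partial_{\tilde\xi}G\|$, we obtain \eqref{WQ}.\qed

\subsection{Proof of the a priori bounds and of the reduction}

\subsubsection{Proof of Lemma \ref{lemapr}: A priori bounds}

We prove \eqref{A1} and \eqref{A2} uniformly over the family of operators $h(D)+\sum_rc_rV_r$ with deterministic $c_r\in[0,1]$. This family contains $h(D)$, and we still write $H=h(D)+V$ for its members. Let $P_\eta$ be the spectral projection of $H$ on $[E-\eta,E+\eta]$. Estimate \eqref{A1} is trivial for $\eta=1$.

\step{Step 1. Estimate \eqref{A1} at $\eta$ implies \eqref{A2} at $\eta$.} Fix a scale $r$ and $\kappa>0$. Let $n:=\lceil\e^{-\kappa}(1+\alpha_r^2r/\eta)\rceil$, and realize $V_r$ as $n^{-1/2}\sum_{j\le n}V_r^j$ with independent copies $V_r^j$. The operator $H^j:=H-c_rn^{-1/2}V^j_r$ is independent of $V^j_r$, and it has the law of a member of the family. So $Y_j:=|H^j-z|^{-1/2}$ satisfies \eqref{A1}. Since $\|Y_j\|\le\eta^{-1/2}$, Lemma \ref{lemnck} and \eqref{VQ} give
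\begin{equation}\label{pieces}
\|Y_jV^j_rY_j\|+r\,\|Y_j'Z[V^j_r,b]Y_j\|\prec\alpha_r(r/\eta)^{1/2}.
\end{equation}
By the choice of $n$, the event $\{\|Y_j(H-H^j)Y_j\|\le\frac12\}$ is overwhelming. On this event, the same bound holds for $\tilde Y_j:=|H^j-\tilde z|^{-1/2}$, where $\tilde z=E+i\tilde\eta$ and $\tilde\eta\ge\eta$. Thus $\tilde Y_j(H-\tilde z)\tilde Y_j$ is within $\frac12$ of a unitary operator, and
\[
\|Y_j^{-1}P_{\tilde\eta}\|\le\|\tilde Y_j^{-1}P_{\tilde\eta}\|\le2\|\tilde Y_j(H-\tilde z)P_{\tilde\eta}\|\lesssim\tilde\eta^{1/2}.
\]
Summing over dyadic $\tilde\eta$ gives $\|Y_j^{-1}Y\|\prec1$. We may therefore replace $Y_j,Y'_j$ by $Y,Y'$ in \eqref{pieces}. We sum over $j$ and use that $\kappa$ is arbitrary, which yields
\[
\|Y'Z[V_r,b]Y\|\prec(1+\alpha_r^2r/\eta)^{1/2}\alpha_r(r\eta)^{-1/2}\le\alpha_r\eta^{-1/2}+\alpha_r^2\eta^{-1}.
\]
The sum over $r$ is $\lesssim\nu\eta^{-1/2}$.

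\step{Step 2. Estimate \eqref{A1} at $\eta$ implies \eqref{A1} at $\nu\sqrt\eta$.} Cover a neighborhood of $\{|k|\in I\}$ by finitely many small balls, and let $b$ be a member of a real subordinate partition of unity. By Lemma \ref{lemsym}, on $\supp b$ we can write $h(k)=e\cdot k+h_1(k)$, where $|e|=1$, $h_1$ is bounded in $C_c^\infty$, and $|\nabla h_1|\le\frac14$ everywhere. For $c\in\R$ and a large constant $\rho$, put
\[
\vartheta(x):=\arctan\frac{e\cdot x-c}\rho,\qquad w(x):=\Big\la\frac{e\cdot x-c}\rho\Big\ra^{-1}.
\]
We have $\vartheta(y)-\vartheta(x)=\rho^{-1}w(x)w(y)\big(e\cdot(y-x)+O(\rho^{-1}\la x-y\ra^C)\big)$. Hence
\[
i[e\cdot D+h_1(D),\vartheta]=\rho^{-1}w\big(1+e\cdot\nabla h_1(D)+O(\rho^{-1})\big)w .
\]
By \eqref{Vloc}, $\sup_c\|w^{-1}[V,\vartheta]w^{-1}\|\prec\nu$. So, on an overwhelming event and for all $u$ and $c$,
\[
\|wbu\|^2\lesssim\la bu,i[H,\vartheta]bu\ra\lesssim|\la\vartheta bu,b(H-E)u\ra|+|\la u,b\vartheta[V,b]u\ra| .
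\]
Take $u=P_{\tilde\eta}u$ of norm $1$, with $\nu\sqrt\eta\le\tilde\eta\le\eta$. The first term on the right is $O(\tilde\eta)$. The second is $\lesssim\eta\|Yb\vartheta[V,b]Y\|\prec\nu\sqrt\eta$ by Step 1. This also holds with a supremum over $c$. Indeed, $V$ lives in $B_{2\Lambda}$, so up to a negligible error it is enough to take $c$ in a $\Lambda^{-1}$-net of $[-\Lambda^2,\Lambda^2]$.

A ball of radius $r\geq1$ is covered by $O(r)$ slabs $\{|e\cdot x-c|\le1\}$. Therefore $\sup_x\|\one_{B_r(x)}bP_{\tilde\eta}\|^2\prec r\tilde\eta$. For the remaining frequencies,
\[
\big\|(1-\textstyle\sum b)P_{\tilde\eta}\big\|^2\lesssim\|(h(D)-E)P_{\tilde\eta}\|^2\prec(\tilde\eta+\nu)^2\lesssim\tilde\eta .
\]
Finally, $Y(E+i\nu\sqrt\eta)^2\lesssim Y(E+i\eta)^2+\sum\tilde\eta^{-1}P_{\tilde\eta}$, where $\tilde\eta$ runs over the numbers $2^j\nu\sqrt\eta\le\eta$, $j\ge0$. This proves the claim.

After $j$ iterations we reach $\eta_j=\nu^{2-2^{1-j}}$. Passing from $\eta_j$ to $\nu^2$ increases $Y^2$ by a factor at most $\nu^{-2^{1-j}}$. Since $j$ is arbitrary, \eqref{A1} holds for all $\eta\ge\nu^2$, and then so does \eqref{A2}.

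\step{Step 3. Proof of \eqref{A3}.} Since $\sum_{r_Q=r}w_Q^{-2d}\lesssim1$, estimate \eqref{A1} bounds the sum by $r/\eta$. By the Cauchy--Schwarz inequality, the sum is also $\lesssim r^d\sum_y\|\one_yYu\|^4$.

Let $\ell:=\nu^{-2/5}$ and $Z_\ell:=\zeta(\ell(h(D)-E))$, where $\zeta\in C^\infty_c(\R)$ equals $1$ near $0$. By \eqref{off}, $\|(1-Z_\ell)Y\|\prec\ell$. The level sets of $h$ near $I$ are smoothly close to spheres. By the Stein--Tomas theorem \cite[Chapters VIII and IX]{St}, their Fourier extension operators are uniformly bounded from $L^2$ to $L^6(\R^d)$, because $6\ge2\frac{d+1}{d-1}$. The coarea formula then gives $\|Z_\ell\|_{L^2\to L^6}\lesssim\ell^{-1/2}$.

For cubes $Q,Q'$ of side $\ell$, we also have $\|\one_QZ_\ell\one_{Q'}\|\lesssim_Nw_Q(x_{Q'})^{-N}$. Interpolating, $\|\one_QZ_\ell\one_{Q'}\|_{L^2\to L^4}\lesssim_N\ell^{-3/8}w_Q(x_{Q'})^{-N}$. Summing over a tiling by such cubes, and using \eqref{A1},
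\[
\sum_y\|\one_yZ_\ell Yu\|^4\le\|Z_\ell Yu\|_{L^4}^4\lesssim\ell^{-3/2}\sum_{Q'}\|\one_{Q'}Yu\|^4\prec\ell^{-1/2}\eta^{-1}.
\]
Hence $\sum_y\|\one_yYu\|^4\prec\ell^4+\ell^{-1/2}\nu^{-2}\lesssim\nu^{-2+1/5}$, uniformly in $u$.\qed

\subsubsection{Proof of Lemma \ref{lemcomp}: Comparison of evolutions}

Let $R_j:=(H_j-z)^{-1}$. For $t>0$ and unit vectors $u,u'$,
\[
\la u',(e^{-itH_1}-e^{-itH_2})\chi(H_2)u\ra=\frac1{2\pi i}\int_\R e^{-itz}\la u',R_1(U_2-U_1)R_2\chi(H_2)u\ra\,dE .
\]
Take $t\le1/\eta$. For $E\in I$ we have $\|Y_0^{-1}R_jY_0^{-1}\|\le2$ on the overwhelming event. Also $\int_I\|Y_0u\|^2dE\lesssim\log(2/\eta)\|u\|^2$ for every $u$. So $I$ contributes $\prec m$.

For $E\notin I$, we use $\int_\R\|R_1^*u'\|^2dE=\pi/\eta$ and $\int_{\R\setminus I}\|R_2\chi(H_2)u\|^2dE\lesssim1$. This contribution is $\lesssim\eta^{-1/2}\|U_1-U_2\|\prec m$.

Thus $\|(e^{-itH_1}-e^{-itH_2})\chi(H_2)\|\prec m$ for $t\le1/\eta$. Since $\chi(H_2)$ commutes with $H_2$, telescoping gives the bound $m(1+\eta t)$ for all $t$. Finally $\chi(h(D))f=f$ and $\|\chi(H_2)-\chi(h(D))\|\lesssim\|U_2\|$, so $\|\chi(H_2)f-f\|\prec\nu$.\qed

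\subsubsection{Proof of Proposition \ref{propred}: Gaussian reduction}

Let $W:=\theta(\cH-h(D)-\Gamma[g_\e])\theta$. Inequality \eqref{pisier} reduces norms of $W$ to the same norms of $\sum_Q\theta(\partial_{\xi'_Q}\partial_{g''_\e}\cH)\theta$. The joint law of these summands is invariant under independent sign changes. By \eqref{WQ}, $\|W\|\prec\varpi\nu$.

By \eqref{A1}, $\|w_Q^{-d}Y_0\|^2\prec\min\{r_Q,\eta^{-1}\}$. Lemmas \ref{lemnck} and \ref{lemder} therefore give
\begin{equation}\label{Y0V}
\|Y_0V_rY_0\|\prec m_r,\qquad\|Y_0WY_0\|\prec\varpi\sum_{r\ge1}m_r,\qquad m_r:=\alpha_r\eta^{-1/2}\min\{r,\eta^{-1}\}^{1/2}.
\end{equation}
The sum of the $m_r$ is $\lesssim\nu\eta^{\beta/2-1}$ if $\beta<1$, and $\prec\nu\eta^{-1/2}$ if $\beta\ge1$. In both cases it is $\prec(\eta T_\e)^{-1/2}$ when $\eta\ge1/T_\e$. We apply Lemma \ref{lemcomp} with $\eta=\e^{-\kappa}/T_\e$ and $\kappa$ arbitrarily small. This gives
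\[
\|(e^{-it(H+W)}-e^{-itH})f\|\prec\varpi(1+t/T_\e).
\]

We now remove the cutoffs. Since $[x,\cH]$ is bounded, $\|xe^{-it\cH}f\|\lesssim1+|t|$. Duhamel's formula then gives $\|(e^{-it\cH}-e^{-it(H+W)})f\|\lesssim(1+|t|)^2/\Lambda$, which is $O(\e^4)$ for $|t|\le\e^{-3}$. Integrating this bound against $\hat\chi$, and using $\|V+W\|\prec\nu$, we also get
\begin{equation}\label{chif}
\|\chi(\cH)f-f\|+\|\chi(H)f-f\|\prec\nu .
\end{equation}
The estimate follows, because $e^{-it\sqrt{\cL_\e}}\chi(\cH)=e^{-it\cH}\chi(\cH)$.

For the last assertion, note that $\varpi\lesssim\nu^\delta$ since $\beta<2$. If $\beta<1$, then $\varpi\lesssim\nu$ and $\nu\cdot\nu^{-2}/T_\e=\nu^{\beta/(2-\beta)}$.\qed

\subsection{Proof of the refined resolvent estimates}

\subsubsection{Proof of Lemma \ref{lemself}: Self-energy}

By independence, $\cS_1[X]=\sum_Q\E'[V'_Q,b]XV'_Q$. A decomposition into dyadic annuli gives $\|w_Q^{-d}Xw_Q^{-d}\|\lesssim r_Q^{1+s}\|X\|_\loc$. By \eqref{VQ} and $\sum_{r_Q=r}w_Q^{-2d}\lesssim1$,
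\[
\|\cS_1[X]\|\lesssim\sum_{r\ge1}\alpha_r^2\,r^{-1}r^{1+s}\|X\|_\loc\lesssim\nu^2\|X\|_\loc,
\]
because $s<\beta$. The same argument applies to $\cS_2$. For $\cS$ the factor $r^{-1}$ is absent, and the sum converges if $\beta>1$, because then $1+s<\beta$.

These bounds also hold with $\Gamma[g_\e]$ in place of $V$. In that case, the spectral representation of $g_\e$ gives \eqref{SR0} exactly, with $\theta=1$. To pass to $V$, we commute the four factors $\theta$ to the left. This costs $O(\nu^2\Lambda^{-1}\eta^{-2})=O(\e^8)$.

Let $\zeta\in C_c^\infty(\R^d)$ equal $1$ near $\{|k|\in I\}$ and be supported where $|\nabla h|\ge\frac12$. Non-stationary phase gives $\|\one_{B_r}e^{-ith(D)}\zeta(D)\one_{B_r}\|\lesssim_N\la t/r\ra^{-N}$ for $r\ge1$. We integrate this against $e^{itz}$ over $t>0$. The part $(1-\zeta)R_0$ is bounded and Lipschitz in $z$. So, for all $z_1,z_2$ with real parts in $I$ and imaginary parts in $(0,1]$,
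\begin{equation}\label{free}
\|\one_{B_r}R_0(z_1)\one_{B_r}\|\lesssim r,\qquad\|R_0(z_1)-R_0(z_2)\|_\loc\lesssim|z_1-z_2|^s .
\end{equation}
The claims on $\Sigma^b$ and $\Sigma$ follow from \eqref{free}, its adjoint, and the exact identities.\qed

\subsubsection{Proof of Lemma \ref{lemcon}: Contraction}

We use a recursive moment estimate, as is common in random matrix theory (see for instance \cite{HKR}). Let $X:=\Xi(V,V)-\E'\partial_{V'}\Xi(V,V')$, and define the operator $U:=\E'[\Xi(V,V')V']$. For a smooth functional $\mathcal F$ of $V$, Gaussian integration by parts reads $\E[X\mathcal F]=\E\E'[\Xi(V,V')\partial_{V'}\mathcal F]$. We take $\mathcal F=\bar X|X|^{2p-2}$ and extend the derivative of $X$ complex-linearly. This gives
\begin{equation}\label{stein}
\E|X|^{2p}\lesssim_p\E\big[|X|^{2p-2}(|\partial_UX|+|\partial_{U^*}X|)\big].
\end{equation}
In what follows, $Y$ stands for either $Y$ or $Y'$. By \eqref{A1}, $\|Yu_1\|+\|Yu_2\|\prec1$.

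\step{Step 1. Bound on $U$.} Writing each resolvent as $Y\cdot(\text{unitary})\cdot Y$, we have $\Xi(V,V')=\la Y\tilde u_1,M[V',b]Y\tilde u_2\ra$. Here $\tilde u_1,\tilde u_2$ do not depend on $V'$, and $\|\tilde u_1\|\|\tilde u_2\|\prec\eta^{2-n}$. For any vectors $\tilde u_3,\tilde u_4$, independence and \eqref{VQ} give
\[
|\la Y\tilde u_3,UY\tilde u_4\ra|\lesssim\sum_{r\ge1}\alpha_r^2r^{-1}\sum_{r_Q=r}\prod_{j=1}^4\|w_Q^{-d}Y\tilde u_j\| .
\]
The same bound holds for $M[U,b]$. By H\"older's inequality and \eqref{A3},
\begin{equation}\label{YUY}
\|YUY\|+\|YM[U,b]Y\|\prec\eta^{2-n}\sum_{r\ge1}r^{-1-\beta}\min\{r,r^d\nu^{1/5}\}\lesssim\nu^\delta\eta^{2-n}.
\end{equation}
This also holds for $U^*$.

\step{Step 2. Bound on $\partial_UX$.} Since $\partial_UR=-RUR$, the quantity $\partial_UX$ is a finite sum of matrix elements of products of resolvents. We factor each resolvent as above, and examine the junctions between consecutive resolvents. In each term:
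\begin{itemize}
\item exactly $n-2$ junctions are $YY$, of norm at most $\eta^{-1}$;
\item one junction is $YUY$ or $YM[U,b]Y$;
\item in the terms coming from $\Xi(V,V)$, there is at most one further junction $YM[V,b]Y$, which is $\prec1$ by \eqref{A2};
\item in the other terms, two junctions contain $V'$. Together with the factors between them, they form a block $YM\cS_1[Y\Phi Y]Y$ or $Y\cS_2[Y\Phi YM]Y$.
\end{itemize}
By Lemma \ref{lemself} and \eqref{A1}, the norm of such a block is at most $\|\Phi\|$ times a quantity $\prec\eta^{-1}\nu^2\le1$. So \eqref{YUY} gives $|\partial_UX|+|\partial_{U^*}X|\prec\nu^\delta\eta^{4-2n}$. We conclude by \eqref{stein} and H\"older's inequality.\qed

\subsubsection{Proof of Proposition \ref{proploc}: Absence of returns}

We show that $\partial_zR=R^2$ is locally much smaller than $\eta^{-1}$. Let $\nu^2\le\eta\le\eta_1:=\nu^{1/4}$. In this proof, $X\approx X'$ means that for some $C$ and $\delta>0$,
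\[
\sup_x\|\one_{B_r(x)}(X-X')\one_{B_r(x)}\|\prec r^C\nu^\delta\eta^{-1}\qquad\text{for }r\ge1 .
\]
This relation is preserved under multiplication by quasi-local operators. Let $\zeta$ be real and as in the proof of Lemma \ref{lemself}. Set $b_j:=\zeta\,\partial_jh$ and $\tilde b_j:=\zeta\,\partial_jh/|\nabla h|^2$, so that $\sum_jb_j\tilde b_j=\zeta^2$.

\step{Step 1. An equation for $R^2$.} The multiplier $Z:=(1-\zeta)R_0$ is quasi-local, and $(1-\zeta)R=Z-ZVR$. By \eqref{A1} and \eqref{Vloc}, it follows that $(1-\zeta)R^2\approx0$. In the same way $R^2(1-\zeta)\approx0$.

Next, $i[x_j,R]=R\big(\partial_jh(D)+i[V,x_j]\big)R$. On a ball of radius $r$, estimates \eqref{A1}, \eqref{Vloc} and \eqref{off} bound $[x_j,R]$, $R[V,x_j]R$ and $R(1-\zeta)\partial_jh\,R$ by $r^2$, $r\nu/\eta$ and $r\eta^{-1/2}$ respectively. Hence
\[
0\approx Rb_jR=R^2b_j+R^2[V,b_j]R,\qquad\text{and so}\qquad R^2\approx-\sum_j\zeta R^2[V,b_j]R\,\tilde b_j .
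\]
The values of the integral kernel of each term on the right are covered by Lemma \ref{lemcon}, with $n=3$ and $M=1$. We bound the operator norm on a ball by the Hilbert--Schmidt norm. This yields
\begin{equation}\label{R2}
R^2\approx\sum_j\zeta\Big(R\,\cS_2[R^2]\,R+R^2(\cS_1+\cS_2)[R]\,R\Big)\tilde b_j ,
\end{equation}
where $\cS_1,\cS_2$ are formed with $b=b_j$. The supremum over balls is handled as follows. Radii $r\ge\Lambda$ are trivial. Centers in $B_{\Lambda^2}$ reduce to a maximum of $\e^{-C}$ terms. For the other balls, both operators being compared are $O(\e^N)$, because they contain a factor localized near $B_{2\Lambda}$ and the $N$-fold commutators of $R$ with $x$ are $\prec\eta^{-N-1}$.

By \eqref{SR0}, $(\cS_1+\cS_2)[R_0]=O(\e^8)$. This cancellation allows us to replace $(\cS_1+\cS_2)[R]$ by $(\cS_1+\cS_2)[R-R_0]$ in \eqref{R2}.

\step{Step 2. Buckling.} Fix $E\in I$, and put $\Delta(\eta):=\|R-R_0\|_\loc$ and $\Delta_1(\eta):=\eta\|R^2\|_\loc$. The identity $R^*R=\eta^{-1}\operatorname{Im}R$ and \eqref{free} give, with a deterministic constant,
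\[
\|R^*\zeta\one_{B_r(x)}\|^2+\|R\,\tilde b_j\one_{B_r(x)}\|^2\lesssim\eta^{-1}r^{1+s}(1+\Delta).
\]
For $r\le\nu^{-\delta'}$ with $\delta'$ small, we combine this with \eqref{R2} and Lemma \ref{lemself}. For $r\ge\nu^{-\delta'}$, estimate \eqref{A1} gives directly $\eta\,r^{-1-s}\sup_x\|\one_{B_r(x)}R^2\one_{B_r(x)}\|\prec r^{-s}$. So there is a constant $C_1\ge1$ such that, on an overwhelming event and for all $E\in I$ and $\eta\in[\nu^2,\eta_1]$,
\[
\Delta_1\le\nu^\delta+C_1\frac{\nu^2}\eta(1+\Delta)(\Delta_1+\Delta),\qquad
\Delta(\eta)\le\nu^\delta+\int_\eta^{\eta_1}\Delta_1(\tilde\eta)\frac{d\tilde\eta}{\tilde\eta}.
\]
The second inequality uses $\partial_zR=R^2$, the H\"older bound \eqref{free}, and $\|R-R_0\|\prec\nu\eta_1^{-2}=\nu^{1/2}$ at $\eta=\eta_1$.

Let $C_0:=4C_1$. As long as $\Delta\le1$ and $\eta\ge C_0\nu^2$, the first inequality gives $\Delta_1\le2\nu^\delta+C_0\nu^2\eta^{-1}\Delta$. Since $\int_{C_0\nu^2}^\infty C_0\nu^2\tilde\eta^{-2}d\tilde\eta=1$, Gronwall's lemma yields $\Delta\lesssim\nu^\delta|\log\nu|$. By continuity in $\eta$, this bound persists from $\eta_1$ down to $C_0\nu^2$.\qed

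\subsection{Proof of Lemma \ref{lemkin}: Well-posedness}

The operator $\cC^n$ is a bounded jump generator with a smooth kernel, and it acts on each sphere separately. So $e^{\tau\cA^n}$ preserves smoothness and radial supports, and it is a contraction in $L^\infty$.

Let $\mathcal R$ be one of the rotation fields $k_i\partial_j-k_j\partial_i$. Rotations preserve $|k-k'|$ and the surface measure. Therefore
\[
[\mathcal R,\cC^n]b(k)=\int\big((\mathcal R_k+\mathcal R_{k'})\sigma^n\big)\big(b(k')-b(k)\big)dk',\qquad|(\mathcal R_k+\mathcal R_{k'})\sigma^n|\lesssim|k-k'|^{\beta-d},
\]
uniformly in $n$, on compact sets of $k\ne0$. Thus $\|[\mathcal R,\cA^n]b\|_\infty\lesssim\|b\|_\infty+\max_{\mathcal R}\|\mathcal Rb\|_\infty$. By Gronwall's lemma, $e^{\tau\cA^n}b$ is Lipschitz along spheres, uniformly in $n$. Estimate \eqref{trunc} follows, because $\int_{|k-k'|\lesssim1/n}|k-k'|^{\beta-d+1}dk'\lesssim n^{-\beta}$.

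Any solution of \eqref{RTE} can be tested with $e^{iq\cdot x}e^{(\tau-\tau')\cA^n}b$, after a cutoff in $x$ which is then removed. With \eqref{trunc}, this gives \eqref{dual}, and hence uniqueness. For existence, consider the laws of the transport-jump processes with generators $\hat k\cdot\nabla_x+\cC^n$. They conserve $|k|$ and move at unit speed, so they are tight, and they are weakly equicontinuous in $\tau$. Every limit is a solution, because $\cC^nb\to\cC b$ uniformly for test functions $b$.\qed

\subsection{Proof of the main results}

By Proposition \ref{propred}, we may replace $\psi_\e(t)$ by $\psi(t):=e^{-itH}f$. Except in Section \ref{sphase}, we fix $\eta:=C_0\nu^2$ and write $\psi_z:=R(z)f$. For $E\in I$, estimates \eqref{A1} and \eqref{off} and interpolation give
\begin{equation}\label{psiz}
\|\psi_z\|\prec\nu^{-1},\qquad\big\||h(D)-z|^s\psi_z\big\|\prec\nu^{s-1},\qquad\|(1-\theta^4)\psi_z\|\prec\Lambda^{-1}\eta^{-2}\lesssim\e^6 .
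\end{equation}
The last bound comes from $\|xRf\|\prec\eta^{-2}$. By \eqref{chif} and the spectral theorem, for each $c>0$,
\begin{equation}\label{outside}
\int_{\operatorname{dist}(E,\,\supp\chi)\ge c}\|\psi_z\|^2dE\prec1+\nu^2\eta^{-1}\lesssim1 .
\end{equation}

\subsubsection{Proof of Theorem \ref{th1}: Radiative transfer}

Fix $q\in\R^d$ and let $M:=e^{i\nu^2q\cdot x}$. For bounded $b$, define
\[
\cW(\tau;b):=\la\psi(\tau\nu^{-2}),Mb(D)\psi(\tau\nu^{-2})\ra,\qquad\text{so that }|\cW(\tau;b)|\le\|b\|_\infty\|f\|^2 .
\]
In Steps 1 to 3, $b$ is smooth with compact support in $\{|k|\in\operatorname{int}I_0\}$.

\step{Step 1. The collision term at fixed frequency.} For $h(k)\in I$, set
\[
\cC_\e b(k):=-i\big(\Sigma^b_{h(k)+i0}-\Sigma^b_{h(k)-i0}\big)(k)=2\pi\int_{h(k')=h(k)}\sigma_\e(k,k')\frac{b(k')-b(k)}{|\nabla h(k')|}\,dk',
\]
and set $\cC_\e b(k):=0$ otherwise. The integrand is $O(|k-k'|^{\beta-d+1})$, which is uniformly integrable on the level sets of $h$. This justifies the second equality. By Lemma \ref{lemsym}, it also shows that $\cC_\e b\to\cC b$ uniformly.

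Let $X:=iM[V,b]-\nu^2M\,\cC_\e b$. We claim that
\begin{equation}\label{fixedE}
|\la\psi_{z'},X\psi_z\ra|\prec\nu^\delta\qquad\text{for }E,E'\in I_0 .
\end{equation}
By Lemma \ref{lemcon} with $n=2$, up to an error $\prec\nu^\delta$,
\[
\la\psi_{z'},M[V,b]\psi_z\ra=-\big\la\psi_{z'},\big(\cS_2[R(\bar z')M]+M\cS_1[R(z)]\big)\psi_z\big\ra .
\]
By \eqref{psiz}, changing the operator in parentheses by a term of norm $\prec\nu^{2+\delta}$ produces an acceptable error. By Proposition \ref{proploc} and Lemma \ref{lemself}, we may therefore replace $R$ by $R_0$. We may then move $M$ to the left in $\cS_2$. Indeed, $\|[R_0,M]\|_\loc\lesssim\nu^{2s}$ by \eqref{free}, and $\|[V_Q,M]\|_Q\lesssim\nu^2\alpha_{r_Q}$ by \eqref{VQ}. By \eqref{SR0}, the operator becomes $\theta^4\nu^2M(\Sigma^b_z-\Sigma^b_{\bar z'})$. Finally, Lemma \ref{lemself} gives, for all $k$,
\[
\big|-i(\Sigma^b_z-\Sigma^b_{\bar z'})(k)-\cC_\e b(k)\big|\lesssim|h(k)-z|^s+|h(k)-z'|^s .
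\]
Since $M$ shifts frequencies by $O(\nu^2)$, the claim follows from \eqref{psiz}.

\step{Step 2. Return to the time variable.} Let $\mathfrak r(t):=\la\psi(t),X\psi(t)\ra$. Then $\sup_t|\mathfrak r(t)|\lesssim\|X\|\prec\nu$. Plancherel's formula gives
\[
\int_0^\infty e^{i\omega t-2\eta t}\,\mathfrak r(t)\,dt=\frac1{2\pi}\int_\R\la\psi_{E+i\eta},X\psi_{E+\omega+i\eta}\ra\,dE .
\]
For $|\omega|\le\nu^{1/2}$ this is $\prec\nu^\delta$. To see it, use \eqref{fixedE} when both energies lie in $I_0$, and use \eqref{outside} with $\|X\|\prec\nu$ otherwise.

Now write $\int_0^{\tau\nu^{-2}}\mathfrak r\,dt=\int_0^\infty\Upsilon(t)e^{-2\eta t}\mathfrak r(t)\,dt$, with $\Upsilon(t):=e^{2\eta t}\one_{[0,\tau\nu^{-2}]}(t)$. The total variation of $\Upsilon$ is $O_\tau(1)$. We convolve $\Upsilon$ with a mollifier of width $\nu^{-1/2}$ whose Fourier transform is supported in $|\omega|\le\nu^{1/2}$. This changes the integral by $\prec\nu^{-1/2}\nu$. The Fourier transform of the mollified function has $L^1$ norm $O(|\log\nu|)$. Hence $|\int_0^{\tau\nu^{-2}}\mathfrak r\,dt|\prec\nu^\delta$.

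The derivative of $\la\psi,Mb\psi\ra$ is $\la\psi,i[H,Mb]\psi\ra$. We have $i[h(D),M]=i\nu^2M\,q\cdot\nabla h(D)+O(\nu^4)$ and $\|[V,M]\|\prec\nu^3$. It follows that
\[
\operatorname{Err}(\tau;b):=\cW(\tau;b)-\cW(0;b)-\int_0^\tau\cW(\tau';\cA b)\,d\tau'
\]
tends to $0$ in $L^1(\Omega)$, uniformly for $\tau$ and $b$ in bounded sets.

\step{Step 3. Identification of the limit.} Let $b_{\tau'}:=e^{(\tau-\tau')\cA^n}b$. Since $\operatorname{Err}$ is linear in $b$, an integration by parts gives
\[
\cW(\tau;b)-\cW(0;b_0)=\int_0^\tau\cW\big(\tau';(\cA-\cA^n)b_{\tau'}\big)d\tau'+\operatorname{Err}(\tau;b)-\int_0^\tau\operatorname{Err}(\tau';\partial_{\tau'}b_{\tau'})\,d\tau' .
\]
We let $\e\downarrow0$ and then $n\to\infty$. By \eqref{trunc} and \eqref{dual}, $\cW(\tau;b)\to\int e^{iq\cdot x}b\,d\mu_\tau$ in $L^1(\Omega)$. Fourier inversion in $x$ and dominated convergence give the first assertion of the theorem.

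\step{Step 4. The energy density.} Take $q=0$ and $0\le b\le1$, with $b=1$ on the spheres that meet $\supp\hat f$. The conservation laws in Lemma \ref{lemkin} show that $\|(1-b)\psi_\e(t)\|\to0$ in probability. Hence $\int b(\nu^2x)|\psi_\e(t)|^2dx\to\int b(x)\,d\mu_\tau$ for all $b\in C_c^\infty(\R^d)$.

We have $|\psi_\e|^2=|\partial_tu_\e|^2+|\sqrt{\cL_\e}u_\e|^2$. By \eqref{chif}, we may replace $u_\e$ by $u:=\chi(\cH)u_\e$, which is bounded in $H^1$ and satisfies $\sqrt{\cL_\e}u=\cH u$ and $\cL_\e u=\cH^2u$. For $b_\nu:=b(\nu^2\cdot)$ we have $\|[\cH,b_\nu]\|\lesssim\nu^2$. Thus
\[
\int b_\nu\nabla u\cdot a_\e\nabla u=\la\cH^2u,b_\nu u\ra+O(\nu^2)=\int b_\nu|\sqrt{\cL_\e}u|^2+O(\nu^2).
\]
This proves \eqref{energy}.\qed

\subsubsection{Proof of Theorem \ref{th2} for $\beta>1$: Exponential damping}

Let $0\le\tilde\chi\le1$ be a smooth cutoff supported in $I$ and equal to $1$ near $I_0$. Put $\Sigma(k):=\tilde\chi(h(k))\Sigma_{h(k)+i0}(k)$. This symbol is bounded and $\operatorname{Im}\Sigma\ge0$. Since $|k-k'|^{\beta-d}$ is now integrable on spheres, the argument used for $\cC_\e$ shows that $\operatorname{Im}\Sigma\to\gamma$ on $\supp\hat f$.

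Gaussian integration by parts gives $\E[V\psi_z]=-\E[\cS[R]\psi_z]$. Therefore
\[
\mathfrak e_z:=\big(h(D)-\nu^2\Sigma(D)-z\big)\E\psi_z-f=-\E\big[(V+\nu^2\Sigma)\psi_z\big]=\E\big[(\cS[R]-\nu^2\Sigma)\psi_z\big].
\]
For $E\in I_0$ we use the last expression. Proposition \ref{proploc}, Lemma \ref{lemself} and \eqref{psiz} give $\|\mathfrak e_z\|\lesssim\nu^{1+\delta}$. For $E\notin I_0$ we use the middle expression, and \eqref{outside} gives $\int_{\R\setminus I_0}\|\mathfrak e_z\|^2dE\prec\nu^2$. With $R_\Sigma:=(h(D)-\nu^2\Sigma(D)-z)^{-1}$, inversion of the Laplace transform yields
\[
\E\psi(t)-e^{-it(h-\nu^2\Sigma)(D)}f=\frac1{2\pi i}\int_\R e^{-itz}R_\Sigma\,\mathfrak e_z\,dE .
\]
We test this identity with $\chi(h(D))u$, where $\|u\|=1$. The integral of $\|R_\Sigma^*\chi(h(D))u\|^2$ is $O(\nu^{-2})$ over $\R$, and $O(1)$ over $\R\setminus I_0$. So the result is $O(\nu^\delta)$ for $t\le\tau\nu^{-2}$. The remaining component is small as well: $\|(1-\chi(h(D)))\psi(t)\|\prec\nu$ by \eqref{Vloc} and \eqref{chif}. We have shown that
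\[
\sup_{t\le\tau\nu^{-2}}\big\|\E\psi_\e(t)-e^{-it(h-\nu^2\Sigma)(D)}f\big\|\lesssim\nu^\delta .
\]
This gives (ii). By Lemma \ref{lemsym}, $h-\nu^2\Sigma=|k|+O(\nu^2)$ on $\supp\hat f$. So (i) follows from the identity $\E\|\psi_\e-\bar\psi\|^2=2\operatorname{Re}\la\bar\psi-\E\psi_\e,\bar\psi\ra$.\qed

\subsubsection{Proof of Theorem \ref{th2} for $\beta<1$: Fractional phase}\label{sphase}

Write $T:=T_\e$, so that $\nu=T^{\beta/2-1}$, and let $t\le\tau T$. Let $\rho\sim T^{1-\kappa_0}$ be dyadic, where $\kappa_0>0$ is small and fixed. Below, the exponents $C$ depend only on $d$. Put
\[
g^>:=\sum_{Q\in\cQ,\ r_Q\ge\rho}\xi_Q,\qquad H^>:=h(D)+\theta\,\Gamma[g^>]\,\theta .
\]

\step{Step 1. Removal of the small scales.} Take $\eta=\e^{-\kappa}/T$ with $\kappa$ arbitrarily small. In \eqref{Y0V}, we have $\sum_{r<\rho}m_r\lesssim(\rho/T)^{(1-\beta)/2}$. The quantity $\nu\eta^{-1/2}$ obeys the same bound. By Lemma \ref{lemcomp},
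\[
\|\psi(t)-e^{-itH^>}f\|\prec T^{-\kappa_0(1-\beta)/2}.
\]

\step{Step 2. Eikonal approximation.} Define $\Theta^>$ like $\Theta_\e$, with $g^>$ in place of $g_\e$. Set $u(t,k):=e^{-i\Theta^>(t,k)}\hat f(k)$, and let $\psi^>(t)$ have Fourier transform $e^{-it|k|}u(t,k)$. By \eqref{gQ}, $\sup_{B_\Lambda}|\nabla^jg^>|\prec\alpha_\rho\rho^{-j}$, and $\alpha_\rho\lesssim T^{-1+\kappa_0}$. Hence $\|\nabla_k^ju\|_\infty\prec T^{2\kappa_0j}$.

By non-stationary phase, $\psi^>(t)$ is $\prec\e^N\la x\ra^{-N}$ outside $B_{2(1+\tau)T}$. By \eqref{crude}, we may therefore replace $\theta\Gamma[g^>]\theta\psi^>$ by $\Gamma[\xi]\psi^>$. Here $\xi$ is $g^>$ times a smooth cutoff at scale $T$ that equals $1$ on $B_{3(1+\tau)T}$. Write $\xi(x)=\int e^{iq\cdot x}\check\xi(q)\,dq$. By the Cauchy--Schwarz inequality and Plancherel's formula,
\[
\int|\check\xi(q)|\la\rho q\ra^2dq\prec\alpha_\rho(T/\rho)^{d/2}.
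\]
The Fourier transform of $\Gamma[\xi]\psi^>$ is
\[
\int\check\xi(q)\,v(k,k-q)\,e^{-it|k-q|}u(t,k-q)\,dq .
\]
We replace the factor multiplying $\check\xi(q)$ by $v(k,k)e^{-it|k|}e^{itq\cdot\hat k}u(t,k)$. For each $q$, the error in $L^2(dk)$ is $\lesssim|q|(1+\|\nabla_ku\|)+t|q|^2$. After integration in $q$, it is $\prec T^{-2+C\kappa_0}$. The main term equals $v(k,k)\,g^>(t\hat k)\,e^{-it|k|}u(t,k)$. By Lemma \ref{lemsym}, we obtain
\[
\|(i\partial_t-H^>)\psi^>\|\prec T^{-2+C\kappa_0}+\nu\alpha_\rho+\nu^2 .
\]
For small $\kappa_0$, the right-hand side is $O(T^{-1-\delta})$. Duhamel's formula gives $\|e^{-itH^>}f-\psi^>(t)\|\prec T^{-\delta}$.

\step{Step 3. Conclusion.} After the change of variables $q\mapsto q/T$,
\[
\operatorname{Var}\Theta_\e(\tau T,k)=\frac{(k\cdot Kk)^2}{4|k|^2}\int T^{2-d}S_\e(q/T)\Big|\int_0^\tau e^{it'q\cdot\hat k}dt'\Big|^2dq .
\]
Here $T^{2-d}S_\e(q/T)\to S_0(q)$. The integrand is dominated by $C|q|^{\beta-d}\min\{\tau^2,|q\cdot\hat k|^{-2}\}$, whose integral is a finite multiple of $\tau^{2-\beta}$. So the variance is $\lesssim\tau^{2-\beta}$ on $\supp\hat f$, and it converges to $2\gamma(k)\tau^{2-\beta}$. As $\Theta_\e$ is Gaussian with stationary increments, this identifies its limit law.

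The variance of $\Theta_\e-\Theta^>$ is bounded by the same integral restricted to $|q|\gtrsim T/\rho$, so it tends to $0$. Together with Steps 1 and 2, this proves (iii). Statement (i) follows from (iii) and the bound on the variance. Statement (ii) follows from (iii) and $\E e^{-i\Theta_\e}=e^{-\operatorname{Var}\Theta_\e/2}$.\qed

\medskip
For $\beta=1$, the assertion in Remark \ref{rem2} follows from Proposition \ref{propred}, Lemma \ref{lemsym}, and Lemma \ref{lemcomp} with $U_1=V$, $U_2=0$ and $\eta=\e^{1-\kappa}$. The hypotheses of that lemma hold with $m=\e^{\kappa/2}$ by \eqref{Y0V}.

\appendix

\section{Probabilistic tools}

Let $\Phi$ be a smooth function of a centered Gaussian vector $g$, with values in a Banach space. The Maurey--Pisier inequality \cite[Theorem 2.2]{Pi1} states that $\|\Phi-\E\Phi\|_{L^p}\le\frac\pi2\|\partial_{g'}\Phi\|_{L^p}$ for $p\ge1$. We apply it first to $\Phi(g)-(\E\partial\Phi)[g]$, and then to $\partial_{g'}\Phi$ with $g'$ fixed. This gives
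\begin{equation}\label{pisier}
\big\|\Phi(g)-\E\Phi-(\E\partial\Phi)[g]\big\|_{L^p}\le\frac{\pi^2}4\|\partial_{g'}\partial_{g''}\Phi(g)\|_{L^p}.
\end{equation}
The proof in \cite{Pi1} only differentiates along the paths $g\sin t+g'\cos t$. For $\Phi=\theta\cH\theta$, this is justified by \eqref{crude}.

The noncommutative Khintchine inequality of Lust-Piquard \cite[Section 9.8]{Pi2} states that, for independent random signs $\epsilon_j$, for $p\ge2$, and with $\mathfrak S_p$ the Schatten class,
\[
\Big(\E\Big\|\sum_j\epsilon_jX_j\Big\|_{\mathfrak S_p}^p\Big)^{1/p}\lesssim\sqrt p\,\Big\|\Big(\sum_jX_jX_j^*+X_j^*X_j\Big)^{1/2}\Big\|_{\mathfrak S_p}.
\]

\begin{lemma}\label{lemnck}
Let $Q$ range over at most $\e^{-C}$ disjoint cubes of the same side. Let $Z_1,Z_2,(X_Q)_Q$ be random operators whose joint law is invariant under each change $X_Q\mapsto-X_Q$. Assume that $\|Z_1^*X_QZ_2\|_{\mathfrak S_{2d}}\prec\e^{-C}$, and that for some $m,\varrho,z_1,z_2\ge\e^C$,
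\[
\|w_Q^dX_Qw_Q^d\|\prec m,\qquad\|Z_j\|\prec z_j,\qquad\|w_Q^{-d}Z_j\|\prec\varrho z_j .
\]
Then $\big\|\sum_QZ_1^*X_QZ_2\big\|\prec m\varrho z_1z_2$.
\end{lemma}

\begin{proof}
Insert independent signs and condition on the operators. We have
\[
\sum_QZ_1^*X_QZ_2Z_2^*X_Q^*Z_1\le\max_Q\big(\|w_Q^dX_Qw_Q^d\|\,\|w_Q^{-d}Z_2\|\big)^2\;Z_1^*\Big(\sum_Qw_Q^{-2d}\Big)Z_1,
\]
and a symmetric bound for the other sum. So the square function has operator norm $\prec m\varrho z_1z_2$. Its $\mathfrak S_{2d}$ norm is $\prec\e^{-C}$. By interpolation, its $\mathfrak S_p$ norm exceeds the first bound by a factor at most $\e^{-C/p}$. It remains to take $p$ large.
\end{proof}

The Schatten condition holds in all our applications. By \eqref{crude} and the quasi-locality of $J$ and $\Pi$, each term is a sum of products with a factor that maps $L^2$ into $\la x\ra^{-1}H^1$ with norm $\prec\e^{-C}$. The operator $\la x\ra^{-1}\la D\ra^{-1}$ belongs to $\mathfrak S_{2d}$ by the Kato--Seiler--Simon inequality.

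\section{Decay of the semigroup and large-scale regularity}

Let $|k|\lesssim1$, and let $u$ solve $\partial_tu=\nabla\cdot a\nabla u$ with $u(0)=\nabla\cdot ak$. Since $\beta<d$, the result \cite[Corollary 1]{Cl} and the energy estimate for $t\le1$ give
\[
\E|u(t)|^2+t\,\E|\nabla u(t)|^2\lesssim t^{-1}(1+t)^{-\beta/2}.
\]
By \cite[Corollary 2]{Cl}, the Gaussian average of the flux $a(k+\nabla\phi_k)$ at scale $r\ge1$ has variance $\lesssim r^{-\beta}$.

We have $\nabla\phi_k=\int_0^\infty\nabla u\,dt$, and the field $\varphi$ in the proof of Lemma \ref{lemsym} equals $\e\int_0^\infty e^{-\e^2t}u(t,\cdot/\e)\,dt$. For a stationary field $\Psi$, we have $\|\Psi\|_{H^{-1}}^2=\int_0^\infty e^{-t}\,\E|e^{t\Delta/2}\Psi|^2dt$. Integrating the above bounds, and using $\beta<2$, we find
\begin{equation}\label{homog}
\E\varphi^2+\E\big|\nabla\varphi-\nabla\phi_k(\tfrac\cdot\e)\big|^2+\big\|\big(a(k+\nabla\phi_k)\big)(\tfrac\cdot\e)-k\big\|_{H^{-1}}^2\lesssim\nu^2 .
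\end{equation}

We also use the mean value property of \cite{GNO1}, see also \cite[Appendix B]{Cl}. There is a stationary field $r_*\ge1$, with all moments finite, such that
\[
\int_{B_r(x)}|\nabla u|^2\lesssim(r/\rho)^d\int_{B_\rho(x)}|\nabla u|^2
\]
whenever $\nabla\cdot a\nabla u=0$ in $B_\rho(x)$ and $r_*(x)\le r\le\rho$.

\begin{lemma}\label{lemmor}
Let $u=G(f_0+\nabla^*f_1)$ and $\e/2\le r\le1$. Then
\[
\|\nabla u\|_{L^2(B_r(x))}\lesssim r_*(\tfrac x\e)^{d/2}\,r\log(2/r)\,\mathcal N,\qquad
\mathcal N:=\|f_0\|+\|f_1\|+\sup_{r\le\rho\le1}\rho^{-1}\|f_1\|_{L^2(B_\rho(x))}.
\]
\end{lemma}

\begin{proof}
The energy estimate gives $\|u\|_{H^1}\lesssim\mathcal N$. Let $B^j:=B_{2^jr}(x)$ for $0\le j\le n$, where $2^nr\in(\frac12,1]$. Let $u_j$ solve $\cL_\e u_j=0$ in $B^j$, with $u_j=u$ on $\partial B^j$. By the energy and Poincar\'e inequalities, $\|\nabla(u-u_j)\|_{L^2(B^j)}\lesssim2^jr\mathcal N$. Write
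\[
u=(u-u_0)+\sum_{j<n}(u_j-u_{j+1})+u_n .
\]
We apply the mean value property to $u_j-u_{j+1}$ in $B^j$ and to $u_n$ in $B^n$. The gradient of each term then has $L^2(B^0)$ norm $\lesssim r_*(x/\e)^{d/2}\,2^{-jd/2}\,2^jr\mathcal N$. Since $d\ge2$, the claim follows by summing over $j$.
\end{proof}

\end{document}
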